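\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{note}[theorem]{Note}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\SPS}[1]{\Sigma^{[#1]}\Pi\Sigma}

\title{A Short Rank Argument for Border Depth-Three Circuits\\
in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Orzel (arXiv 2025) proved that, in positive characteristic, some $n$-variate
polynomial needs $\Omega(n)$ product gates in any $\Sigma\Pi\Sigma$ circuit
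approximating it. We give a one-page proof that compares the ranks of two
coefficient matrices. It also raises the bound from $\Omega(n)$ to
$2^{\Omega(n)}$, for an explicit polynomial and over every field of the given
characteristic. We then give a short, complete proof of the other theorem of
that paper, the $\Omega(d(n-d))$ formula lower bound for the elementary
symmetric polynomials.
\end{abstract}

\section{Introduction}
Given a field $\FF$, let $\SPS{k}$ be the class of polynomials of the form
\[
\sum_{i=1}^k\prod_{j=1}^{m_i}\ell_{i,j},
\]
where the $\ell_{i,j}$ are affine and the $m_i$ are unrestricted. Its border
$\overline{\SPS{k}}$ consists of the polynomials that such sums approximate
(see Section~\ref{sec:border}). Kumar \cite{Kum20} showed that, over
$\mathbb{C}$, every homogeneous polynomial lies in $\overline{\SPS{2}}$.
Orzel \cite[Theorem 1.2]{Orz25} showed that, in positive characteristic,
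some polynomial in at most $n$ variables requires $k=\Omega(n)$.
Our main result is a simpler proof of Orzel's theorem, which also gives a
stronger bound.

\begin{theorem}\label{thm:main}
Let $\chr(\FF)=p>0$. For all large $n$, there are explicit homogeneous
multilinear polynomials $f$ and $g$, in at most $n$ variables and with
coefficients in $\{0,1\}$, such that
\begin{enumerate}
\item[(a)] $f$ has degree $4p-2$, and $f\in\overline{\SPS{k}}$ implies
$k=\Omega(n)$;
\item[(b)] $g\in\overline{\SPS{k}}$ implies $k=2^{\Omega(n)}$.
\end{enumerate}
The implied constants depend only on $p$.
\end{theorem}

Either part implies Orzel's theorem. The same paper has a second, independent
theorem \cite[Theorem 1.1]{Orz25} about the elementary symmetric polynomials
$e_d^n=\sum_{S\in\binom{[n]}{d}}\prod_{i\in S}x_i$. We prove it too, in the
following form.

\begin{theorem}\label{thm:formulas}
Over any field and for $1\le d\le n$, a formula computing $e_d^n$ has at least
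$d(n-d+1)/4$ leaves labeled by variables.
\end{theorem}

\subsection{Motivations}
\subparagraph*{Border Complexity.}
The proof in \cite{Orz25}, which is the only earlier proof of the $\Omega(n)$
bound that we know, has three stages. It first converts the circuit into a sum
of projections of elementary symmetric polynomials, the model of Shpilka
\cite{Shp02}. It then applies Newton's identities to bound a quantity called
multilinear strength. Lastly, it builds a polynomial in the coefficients,
indexed by set partitions, and shows by counting modulo $p$ that this
polynomial vanishes when the strength is small. We replace these stages with
one rank estimate, made directly on a product gate.

\subparagraph*{Positive Characteristic.}
Over a fixed finite field, exponential depth-three lower bounds go back to
Grigoriev and Karpinski \cite{GK98} and Grigoriev and Razborov \cite{GR00}.
Those proofs treat the circuit as a function and need the field to be small.
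Superpolynomial bounds are known in characteristic zero \cite{LST21} and over
all fields \cite{For24}. Theorem~\ref{thm:main}(b) shows that a fixed
characteristic is enough for an exponential bound, even over an infinite field
such as $\overline{\FF_p}$. We are not aware of an earlier statement of this.

\subsection{Proof techniques}
\subparagraph*{Proof of Theorem \ref{thm:main}.}
We split the variables into a small group $x$ and a large group $y$, and we
work modulo the squares of the $x$-variables. To see the idea, take $p=2$ and
$P=\prod_j(a_j(x)+v_j(y))$, where $a_j$ is affine with constant term $1$ and
$v_j$ is a linear form. Then $a_j^2\equiv1$, so deleting the factor $a_j$ from
a product has the same effect as multiplying by $a_j$. Extracting the
coefficient of a degree-$r$ monomial in $y$ deletes $r$ factors. All these
coefficients are therefore multiples of the single polynomial $\prod_ja_j$ by
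polynomials of degree at most $r$, and they span a small space. For the hard
polynomial, we make the same coefficients distinct monomials.

The complexity measure is not new. It is the partial derivative method of
Nisan and Wigderson \cite{NW97}, in the skewed form of Kayal, Nair, and Saha
\cite{KNS20}, followed by a multilinear projection as in \cite{KLSS17}; a
similar combination appears in \cite{ERS16}. Unbalanced splits of the variables
are also central to \cite{LST21}. From \cite{Orz25} we take two ideas: the
$p$th power of a linear form has no multilinear monomials, and zero constant
terms can be perturbed away. The step we add is to use the first of these to
give each affine factor an inverse of degree at most $p-1$.

\subparagraph*{Proof of Theorem \ref{thm:formulas}.}
Here our contribution is smaller. The known proof combines a formula
decomposition of Chatterjee, Kumar, She, and Volk \cite{CKSV22}, a lemma
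relating such decompositions to singular loci, and a bound on the dimension of
the singular locus of $e_d^n$ \cite{Orz25}. Xie \cite[Lemma 2.1]{Xie26} gives
a very short proof of that bound from the identity
$\partial_ie_d^n=\sum_{j<d}(-x_i)^je_{d-1-j}^n$. We keep the decomposition and
this identity. We then add the equations $e_1^n=\dots=e_{d-1}^n=0$, which
leaves finitely many points and removes the need for either statement about
singular loci.

\begin{note}
The hard polynomial in \cite{Orz25} has degree $p+1$, which is lower than our
$4p-2$. The theorem stated there places no condition on the degree, and its
implied constant also depends on $p$.
\end{note}

\subsection{Summary}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:rank} proves
Theorem~\ref{thm:main}, and Section~\ref{sec:formulas} proves
Theorem~\ref{thm:formulas}; neither depends on the other.
Appendix~\ref{sec:consequences} records consequences for the symmetric model,
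the determinant, and the permanent.

\section{Preliminaries}\label{sec:prelim}
We write $[n]=\{1,\dots,n\}$, $\binom{S}{c}$ for the family of $c$-element
subsets of $S$, and $\binom{t}{\le c}=\sum_{i=0}^c\binom{t}{i}$. With
$\mathrm{e}=2.718\ldots$, we have the standard estimates
\begin{equation}\label{eq:binom}
(t/c)^c\le\binom{t}{c}\le\binom{t}{\le c}\le(\mathrm{e}t/c)^c
\qquad(1\le c\le t).
\end{equation}
A polynomial is \emph{constant-free} if it vanishes at the origin.

\subsection{Border Complexity}\label{sec:border}
\begin{definition}\label{def:border}
A polynomial $f$ over $\FF$ is in $\overline{\SPS{k}}$ if there is a polynomial
$F$ with coefficients in $\FF[\varepsilon]$ such that $F|_{\varepsilon=0}=f$
and $F$ is in $\SPS{k}$ over $\FF(\varepsilon)$.
\end{definition}
The definition in \cite{Orz25} allows $F=\varepsilon^Nf+\varepsilon^{N+1}G$.
It gives the same class, since one factor of each product can absorb
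$\varepsilon^{-N}$. We need only one fact about approximation.

\begin{observation}\label{obs:rank}
Let $\KK$ be a field and let $M$ be a matrix over $\KK[z]$. Then
$\rank_{\KK}M|_{z=0}\le\rank_{\KK(z)}M$.
\end{observation}
\begin{proof}
A minor that is nonzero at $z=0$ is a nonzero polynomial.
\end{proof}

\subsection{Algebraic Formulas}
A formula is a rooted tree with variables or constants at the leaves and $+$ or
$\times$ at the other vertices. We count only the leaves labeled by variables,
so we may assume that every gate has two children. A formula with $s$ variable
leaves computes a polynomial of degree at most $s$.

\section{The Rank of a Product Gate}\label{sec:rank}
In this section, we prove Theorem~\ref{thm:main}. All fields have
characteristic $p>0$, and we put $q=p-1$. The variables come in two finite
groups, $x=(x_1,\dots,x_t)$ and $y$.

\begin{definition}
For $F\in\KK[x,y]$, the matrix $M_r(F)$ has a row for each monomial $\mu$ of
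degree $r$ in $y$ and a column for each multilinear monomial $\nu$ in $x$. Its
$(\mu,\nu)$ entry is the coefficient of $\mu\nu$ in $F$.
\end{definition}

\begin{lemma}\label{lem:product}
If $P\in\KK[x,y]$ is a product of affine polynomials, then
$\rank M_r(P)\le\binom{t}{\le qr}$.
\end{lemma}
\begin{proof}
Write $P=\prod_j(a_j+v_j)$, where $a_j$ is affine in $x$ and $v_j$ is a linear
form in $y$. By Observation~\ref{obs:rank}, replacing $\KK$ by $\KK(z)$ and
each $a_j$ by $a_j+z$ does not decrease the rank. So we may assume that every
$a_j(0)$ is nonzero.

Let $A=\KK[x]/(x_1^2,\dots,x_t^2)$. The multilinear monomials form a basis of
$A$. In this basis, row $\mu$ of $M_r(P)$ is the coefficient of $\mu$ in the
image of $P$ in $A[y]$.

Taking $p$th powers is additive and $x_i^p=0$ in $A$, so $a_j^p=a_j(0)^p$ in
$A$. Hence $a_j$ has the inverse $a_j^{-1}=a_j^{p-1}/a_j(0)^p$, of degree at
most $q$. In $A[y]$ we can now write
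\[
P=\Big(\prod_ja_j\Big)\cdot\prod_j\big(1+a_j^{-1}v_j\big).
\]
In the second product, a term of degree $r$ in $y$ involves exactly $r$ of the
inverses, so it has degree at most $qr$ in $x$. Thus every row lies in the span
of the $\binom{t}{\le qr}$ elements $\nu\prod_ja_j$, where $\nu$ ranges over
the multilinear monomials in $x$ of degree at most $qr$.
\end{proof}

It remains to write down a polynomial whose matrix has large rank.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For integers $r\ge1$ and $b\ge2q$, let
\[
f_{r,b}=\prod_{i=1}^r\ \sum_{S\in\binom{[b]}{2q}}y_{i,S}\prod_{j\in S}x_{i,j}.
\]
This is a multilinear form of degree $r(2p-1)$ in $r\big(b+\binom{b}{2q}\big)$
variables, of which $t=rb$ are $x$-variables. It has $\binom{b}{2q}^r$
monomials, each with coefficient $1$. No two of them have the same $y$-part or
the same $x$-part, so $\rank M_r(f_{r,b})=\binom{b}{2q}^r$.

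Suppose that $f_{r,b}\in\overline{\SPS{k}}$, and let $F$ be as in
Definition~\ref{def:border}. The map $M_r$ is linear and rank is subadditive.
By \eqref{eq:binom}, Observation~\ref{obs:rank}, and Lemma~\ref{lem:product}
over $\FF(\varepsilon)$,
\[
\Big(\frac{b}{2q}\Big)^{2qr}\le\rank M_r(f_{r,b})\le\rank M_r(F)
\le k\binom{rb}{\le qr}\le k\Big(\frac{\mathrm{e}b}{q}\Big)^{qr}.
\]
Since $4\mathrm{e}<11$, this gives
\begin{equation}\label{eq:bound}
k\ge\Big(\frac{b}{11q}\Big)^{qr}.
\end{equation}

For (a), take $f=f_{2,b}$, with $b$ as large as $n$ variables allow. Then
$n=O(b^{2q})$, and \eqref{eq:bound} gives $k=\Omega(b^{2q})=\Omega(n)$.
For (b), take $g=f_{r,22q}$, with $r$ as large as $n$ variables allow. Then
$r=\Omega(n)$, and \eqref{eq:bound} gives $k\ge2^{qr}$.
\end{proof}

\section{Formulas for the Elementary Symmetric Polynomials}\label{sec:formulas}
In this section, we prove Theorem~\ref{thm:formulas}. The field $\FF$ is
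arbitrary, and we abbreviate $e_j=e_j^n$ and
$\partial_i=\partial/\partial x_i$. We use one textbook fact, a consequence of
Krull's height theorem \cite[Theorem 10.2]{Eis95}: if $m$ polynomials have a
finite, nonempty set of common zeros in $\overline{\FF}^{\,n}$, then $m\ge n$.

We start with a version of the decomposition in \cite{CKSV22}.

\begin{lemma}\label{lem:peel}
Let $d\ge2$, and let $F$ be computed by a formula with $s$ variable leaves.
Then $F=h+\sum_{j=1}^ku_jw_j$, where $\deg h<d$, all $u_j$ and $w_j$ are
constant-free, and $k\le2s/d$.
\end{lemma}
\begin{proof}
We induct on $s$. If $s<d$, take $h=F$ and $k=0$. Otherwise, choose a minimal
subformula with at least $d/2$ variable leaves. It is either a single leaf or
has two children with fewer than $d/2$ variable leaves each, so it has fewer
than $d$ of them. It therefore computes $c+u$, where $c\in\FF$ and $u$ is
constant-free of degree less than $d$.

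Replace this subformula by a new variable $z$. As $z$ occurs once, the output
has degree at most one in $z$. Write it as $F'+(z-c)(c'+w)$, where $c'\in\FF$,
the polynomials $F'$ and $w$ do not involve $z$, and $w$ is constant-free.
Setting $z=c$ shows that $F'$ has a formula with at most $s-d/2$ variable
leaves. Setting $z=c+u$ shows that $F=F'+c'u+uw$. Now apply the inductive
hypothesis to $F'$ and add $c'u$ to the resulting $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formulas}]
Every variable must label a leaf, which settles $d=1$. Let $d\ge2$, take a
formula for $e_d$ with $s$ variable leaves, and write
$e_d=h+\sum_{j=1}^ku_jw_j$ as in Lemma~\ref{lem:peel}. Let
$V\subseteq\overline{\FF}^{\,n}$ be the set of common zeros of
\[
u_1,w_1,\dots,u_k,w_k,\quad e_1,\dots,e_{d-1}.
\]
It contains the origin. We show that it is finite.

On $V$, the product rule gives $\partial_ie_d=\partial_ih$. The identities
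$\partial_ie_1=1$ and $\partial_ie_{j+1}=e_j-x_i\,\partial_ie_j$ give
$\partial_ie_d=(-x_i)^{d-1}$ on $V$. So each $x_i^{d-1}$ agrees on $V$ with the
polynomial $\pm\partial_ih$, which has smaller total degree. By repeating this
substitution, we see that the polynomial functions on $V$ are spanned by the
$(d-1)^n$ monomials with all exponents below $d-1$. Polynomials can take
arbitrary values on any finite set of points, so $|V|\le(d-1)^n$.

It follows that $2k+d-1\ge n$, and hence $s\ge dk/2\ge d(n-d+1)/4$.
\end{proof}

\appendix

\section{Two Consequences}\label{sec:consequences}
Nothing in this appendix is needed for the two theorems. We again assume that
$\chr(\FF)=p>0$ and put $q=p-1$.

The route taken in \cite{Orz25} also yields an $\Omega(n)$ bound in the
symmetric model \cite[Theorem 4.2]{Orz25}. Our proof bypasses that model, but
both of our bounds hold in it.

\begin{corollary}
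Let $d=\deg f_{r,b}$. Suppose that $f_{r,b}$ is approximated by a linear
combination of $k$ polynomials of the form $e_d^m(L_1,\dots,L_m)$, where $m$ is
arbitrary and the $L_j$ are linear forms over $\FF(\varepsilon)$. Then
\eqref{eq:bound} holds.
\end{corollary}
\begin{proof}
The polynomial $e_d^m(L_1,\dots,L_m)$ is the degree-$d$ part of
$P=\prod_j(1+L_j)$. Its matrix is obtained from $M_r(P)$ by zeroing the columns
whose degree is not $d-r$. It therefore satisfies the bound of
Lemma~\ref{lem:product}, and the derivation of \eqref{eq:bound} is unchanged.
\end{proof}

We can also carry the determinant lower bound of \cite{GK98} from a fixed
finite field to all fields of a fixed characteristic, and to the border.

\begin{corollary}
If the $N\times N$ determinant or permanent is in $\overline{\SPS{k}}$, then
$k=2^{\Omega(N)}$, where the implied constant depends only on $p$.
\end{corollary}
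\begin{proof}
Valiant \cite{Val79} showed that there is an absolute constant $C$ with the
following property. Over any field and for $N\ge Cs$, a polynomial with a
formula of size $s$ can be obtained from the $N\times N$ determinant, and from
the $N\times N$ permanent, by substituting variables and constants for the
entries. Such substitutions preserve $\overline{\SPS{k}}$. The definition of
$f_{r,22q}$ is a formula of size $O(r)$, so $f_{r,22q}\in\overline{\SPS{k}}$
for some $r=\Omega(N)$. Now \eqref{eq:bound} gives $k\ge2^{qr}$.
\end{proof}

\end{document}
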